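\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Integer}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{propn}{Proposition}

\begin{document}

\title[Geodesic tubes for the Schr\"odinger equation]{A geodesic tube decomposition for the Schr\"odinger equation in negative curvature, with applications to weighted and bilinear estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schr\"odinger equation, negative curvature, Ehrenfest time, Mizohata--Takeuchi inequality, bilinear Strichartz}

\begin{abstract}
On a negatively curved manifold, the mass of a solution to the Schr\"odinger equation at frequency $\lambda$ is shown to be comparable to a positive sum of tubes of width $\lambda^{-1/2}$ that follow exact geodesics. The width is optimal. The tubes may be as long as any power of $\lambda$, and arbitrarily long on a closed manifold. On a closed manifold we also find a single classical ensemble that tracks the solution for all time, with polynomially small error. As applications we prove lossless inequalities of Stein and Mizohata--Takeuchi type, which are false in flat space, and the bilinear Strichartz estimate in variable negative curvature.
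\end{abstract}

\maketitle

This paper shows that, in negative curvature, the mass of a high frequency wave moves like a positive superposition of particles travelling along geodesics, and continues to do so long after the Ehrenfest time. Our starting point is a theorem of Hern\'andez~\cite{H15}, who bounded the mass of a Euclidean Schr\"odinger wave by a positive sum of arbitrarily long tubes, with a view to proving estimates on spaces such as $\mathbb H^d$. His tubes are only Lipschitz. The tubes of the wavepacket decomposition are straight, but they interfere with one another, and in negative curvature a wavepacket leaves its tube after a distance of order $\log\lambda$. One would like tubes that are positive, long and straight at once. In flat space Cairo's counterexample to the Mizohata--Takeuchi conjecture~\cite{C25} rules this out. We prove that in negative curvature such tubes exist. The instability of the geodesic flow, which destroys individual wavepackets, is what allows us to straighten them.

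Throughout, $M$ is a complete connected Riemannian manifold of dimension $d\ge2$, with sectional curvature at most $-1$ and with bounded geometry. The latter means that the injectivity radius is positive and that the curvature tensor and each of its covariant derivatives are bounded. No assumption is made on the topology or on trapping. Up to scaling, the examples include all closed negatively curved manifolds and all their covers. Let $u_t=e^{it\Delta}u_0$ solve
\[
 i\partial_tu+\Delta u=0 .
\]
We say that $u$ has \emph{frequency} $\lambda$ if the spectral support of $u_0$ for $\sqrt{-\Delta}$ lies in $[\lambda,2\lambda]$.

A \emph{geodesic path} is a curve $\gamma(t)=\zeta(\sigma(t))$, where $\zeta$ is a unit speed geodesic and $\sigma$ is piecewise linear with $\lambda\le\sigma'\le5\lambda$. Given $K\ge1$, we call a bounded function $\omega\ge0$ on $M$ \emph{tempered} if
\begin{equation}\label{tempered}
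 \omega(x)\le\bigl(1+\lambda^{1/2}\dist(x,y)\bigr)^K\omega(y)\qquad\text{for all }x,y\in M.
\end{equation}

\begin{thm}[Geodesic tube decomposition]\label{tube-thm}
For all $K,N\ge1$ there is $C=C(M,K,N)$ with the following property. Let $u$ have frequency $\lambda\ge C$, let $\|u_0\|_{L^2}=1$, and let $0<R\le\lambda^N$. Then there are finitely many geodesic paths $\gamma_i$ and weights $w_i>0$, with $\sum_iw_i=1$, such that
\begin{align}
 \int_M\omega|u_t|^2&\le C\sum_iw_i\,\omega(\gamma_i(t))+\lambda^{-N}\sup\omega,\label{upper}\\
 \sum_iw_i\,\omega(\gamma_i(t))&\le C\int_M\omega|u_t|^2+\lambda^{-N}\sup\omega\label{lower}
\end{align}
for every $|t|\le R$ and every tempered $\omega$. If $M$ is closed, the same holds for every $R>0$, and without the terms $\lambda^{-N}\sup\omega$.
\end{thm}

To see the tubes, put $T_\gamma(x,t)=(1+\lambda^{1/2}\dist(x,\gamma(t)))^{-K}$. On a closed manifold the theorem gives the pointwise equivalence
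\[
 \int_M\bigl(1+\lambda^{1/2}\dist(x,y)\bigr)^{-K}|u_t(y)|^2\,dy\ \approx\ \sum_iw_iT_{\gamma_i}(x,t)
\]
on $M\times[-R,R]$, with constants independent of $u$, $\lambda$ and $R$.

\emph{Remark:} The theorem is false on $\Real^d$, and it is false on every $M$ if the width $\lambda^{-1/2}$ is replaced by any $o(\lambda^{-1/2})$. See Proposition~\ref{sharp-propn}.

The proof has three ingredients. First we represent the wavepacket coefficients of $u$ by a random path in phase space, which follows the geodesic flow but makes small jumps. As in~\cite{H15}, the path is built one step at a time by the Max-Flow Min-Cut theorem. Here the capacities come from the matrix of the propagator, an idea that goes back to Aaronson's work on hidden variables~\cite{A05}; see~\cite{MNRW26} for a recent variant. Second, we show that the jumps have size $O(\lambda^{-1/2})$ even when the paths are reweighted by an arbitrary tempered function. This is what gives multiplicative bounds in regions that carry very little mass. Third, a form of the shadowing lemma of Anosov and Bowen replaces each path by a geodesic. The sign of the curvature enters only at this last stage.

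Applied to stationary solutions, Theorem~\ref{tube-thm} compares each individual eigenfunction with an exactly invariant measure.

\begin{cor}
Let $M$ be closed and $K\ge1$. For every normalized eigenfunction $-\Delta\varphi=\lambda^2\varphi$ with $\lambda$ large, there is a probability measure $\nu$ on the unit tangent bundle, invariant under the geodesic flow, such that $\int\omega|\varphi|^2\approx\int\omega\,d\nu$ for all tempered $\omega$. The constants depend only on $M$ and $K$.
\end{cor}
\begin{proof}
Average \eqref{upper} and \eqref{lower} over $|t|\le R$. Since $\lambda\le\sigma'\le5\lambda$, we get $\int\omega|\varphi|^2\approx\int\omega\,d\nu_R$, where $\nu_R$ is a convex combination of normalized length measures on orbit segments of length at least $2\lambda R$. Any weak limit of $\nu_R$ as $R\to\infty$ is invariant.
\end{proof}

\subsection{Beyond the Ehrenfest Time}
Egorov's theorem compares quantum and classical evolution while a particle travels a distance $c\log\lambda$, see~\cite{BR02}. The version closest to ours is that of Cotler and Hern\'andez~\cite{CH25}. For Hamiltonians on Euclidean phase space, they bound the Wasserstein distance between the quantum and classical evolutions of a Husimi function by $e^{CT}\hbar^{1/2}$. Our second theorem removes all dependence on time, at the price of choosing the classical initial data carefully. Now the particles have constant speed, so they obey the classical equations exactly. For $p\in TM$ let $\gamma_p$ be the geodesic with initial velocity $2\lambda p$.

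\begin{thm}[A classical ensemble for all time]\label{ensemble-thm}
Let $M$ be closed, let $0<\eta<\eps<1/2$, and let $\lambda\ge C(M,\eta,\eps)$. For every solution $u$ of frequency $\lambda$ with $\|u_0\|_{L^2}=1$, there is a positive measure $\nu$ on $TM$, of total mass at most $1+\lambda^{-\eta}$, such that
\[
 \int_E|u_t|^2\le\nu\bigl\{p;\ \dist(\gamma_p(t),E)\le\lambda^{-1/2+\eps}\bigr\}
\]
for every $t\in\Real$ and every Borel set $E\subset M$.
\end{thm}

We prove this in phase space. It follows that the wavepacket distribution of $u_t$ stays within Wasserstein distance $\lambda^{-1/4+o(1)}$ of one solution of Liouville's equation for all time; see~\eqref{wasserstein}.

\emph{Remark:} The measure $\nu$ depends nonlinearly on the whole history of $u$. Thus the theorem constrains the quantum evolution but does not predict it. In particular it says nothing about equidistribution.

\subsection{Weighted Estimates}
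Conjectures of Stein~\cite{S79} and of Mizohata and Takeuchi~\cite{M85} predicted that weighted $L^2$ norms of waves are controlled by integrals of the weight along rays. In flat space both are false~\cite{C25}, and power losses are now known for smooth hypersurfaces~\cite{CGKOZZ26}. In negative curvature they hold with no loss, once the weight is regularized at the scale $\lambda^{-1/2}$. For a bounded function $V\ge0$ on $M$, define its tempered envelope and its Nikodym maximal function by
\begin{align*}
 V^*(x)&=\sup_yV(y)\bigl(1+\lambda^{1/2}\dist(x,y)\bigr)^{-K},\\
 \mathcal NV(x)&=\sup_{\zeta(0)=x}\int_{-5\lambda R}^{5\lambda R}V^*(\zeta(\ell))\,d\ell ,
\end{align*}
where $\zeta$ ranges over unit speed geodesics.

\begin{thm}[Stein and Mizohata--Takeuchi inequalities]\label{MT-thm}
Let $K,N\ge1$. There is $C=C(M,K,N)$ such that, if $u$ has frequency $\lambda\ge C$, $\|u_0\|_{L^2}=1$ and $\lambda^{-1}\le R\le\lambda^N$, then for all bounded measurable $V\ge0$,
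\begin{align}
 \lambda\int_{-R}^R\int_MV|u_t|^2\,dt&\le C\int_M(\mathcal NV)^*|u_0|^2+C\lambda^{-N}\sup V,\label{stein}\\
 \lambda\int_{-R}^R\int_MV|u_t|^2\,dt&\le C\sup\mathcal NV.\label{MT}
\end{align}
If $M$ is closed, both hold for all $R\ge\lambda^{-1}$, and the last term in \eqref{stein} can be dropped.
\end{thm}

The regularization alone does not account for this. The proof of Proposition~\ref{sharp-propn} shows that \eqref{MT}, exactly as stated, fails on $\Real^d$.

\subsection{Bilinear Strichartz}
Bourgain's bilinear estimate~\cite{B98} was extended to closed manifolds, for times up to $\lambda^{-1}$, by Hani~\cite{Ha12}. The case of hyperbolic space, raised in~\cite{H15}, was recently settled by Gavrus~\cite{G26} and by Kapetanios, Rodrigo and Sohinger~\cite{KRS26}. Both proofs rest on an exact product formula for spherical functions. The tube decomposition needs no symmetry.

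\begin{thm}[Bilinear Strichartz]\label{bilinear-thm}
Let $M$ be simply connected. There is $c_0>0$, and for each $N\ge1$ a constant $C$, such that the following holds. If $u$ has frequency $\lambda$, and $v$ is a solution with spectral support in $[0,\mu]$, where $1\le\mu\le c_0\lambda$, then
\[
 \|uv\|_{L^2(M\times[-\lambda^N,\lambda^N])}\le C\,\frac{\mu^{(d-1)/2}}{\lambda^{1/2}}\,\|u_0\|_{L^2}\|v_0\|_{L^2}.
\]
\end{thm}

On $\mathbb H^d$ the estimates of~\cite{G26,KRS26} are global in time, and ours is not. A global estimate is incompatible with $L^2$ eigenfunctions at the two frequencies, and embedded eigenvalues can occur on simply connected manifolds with curvature tending to $-1$~\cite{JL19}.

\subsection{Plan of the Paper}
Section~\ref{packet-section} collects short time estimates for wavepackets. Section~\ref{discrete-section} constructs the random path and bounds its jumps. Theorems~\ref{tube-thm} and~\ref{ensemble-thm} are proved in Section~\ref{decomp-section}. Section~\ref{app-section} proves Theorems~\ref{MT-thm} and~\ref{bilinear-thm} and shows that Theorem~\ref{tube-thm} is sharp.

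\section{Wavepackets and Frequency-Localized Solutions}\label{packet-section}
Until Section~\ref{app-section} we use the notation
\[
 h=\lambda^{-1},\qquad P=-\tfrac12h^2\Delta,\qquad U(s)=e^{-isP/h},\qquad s=2\lambda t .
\]
Thus $u_t=U(s)u_0$. We take $h$ small and $\|u_0\|_{L^2}=1$. Fix $\eps_0\in(0,1/4]$ and put $r_0=h^{1/2-\eps_0}$. Constants may depend on $M,K,N,\eps_0$, but never on $h$, the solution, the weight or the time. The same applies to $O(h^\infty)$, which means $O(h^n)$ for every $n$.

Let $X=\{p\in TM;\ |p|\le3\}$, with the length distance of the Sasaki metric. The base point $x(p)$ and the length $|p|$ are $1$-Lipschitz functions of $p$. Let $\Phi^s$ be the geodesic flow, and put
\[
 \rho(p,q)=1+h^{-1/2}\dist(p,q).
\]
Then $\rho(p,p'')\le\rho(p,p')\rho(p',p'')$. Since the curvature is bounded, there is $\Lambda$ such that
\begin{equation}\label{lip}
 \rho(\Phi^sp,\Phi^sq)\le e^{\Lambda|s|}\rho(p,q)\qquad\text{for }p,q\in X.
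\end{equation}

\subsection{Localization}
Let $\{x_a\}$ be a maximal $h^{1/2}$-separated subset of $M$. Choose real functions $\psi_a$ supported in $B(x_a,2h^{1/2})$ with $\sum_a\psi_a^2=1$ and $|\nabla^n\psi_a|\le C_nh^{-n/2}$. In normal coordinates $y$ at $x_a$, define for $k\in\Integer^d$
\[
 z=(x_a,h^{1/2}k)\in TM,\qquad
 \phi_z=(2\pi h^{1/2})^{-d/2}\,\psi_a\,(\det g)^{-1/4}e^{ik\cdot y/h^{1/2}} .
\]
By Parseval's identity for Fourier series,
\begin{equation}\label{parseval}
 \sum_{x(z)=x_a}|\langle f,\phi_z\rangle|^2=\|\psi_af\|_{L^2}^2 .
\end{equation}
Hence $f\mapsto(\langle f,\phi_z\rangle)_z$ is an isometry, and $f=\sum_z\langle f,\phi_z\rangle\phi_z$.

\begin{lemma}\label{energy-lemma}
Suppose $\|f\|_{L^2}=1$ and the spectral support of $f$ for $h\sqrt{-\Delta}$ lies in an interval $I\subset[1,2]$. Then
\[
 \sum_{\dist(|z|,I)\ge r_0}|\langle f,\phi_z\rangle|^2=O(h^\infty).
\]
\end{lemma}
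\begin{proof}
Fix $k$ with $\dist(h^{1/2}|k|,I)\ge r_0$, and put $E=h|k|^2/2$. Conjugate $P-E$ by the exponential in $\phi_z$ and pass to the variable $y/h^{1/2}$. On $\supp\psi_a$, the resulting differential operator has coefficients that are $O(h^{1/2}(1+E))$ with all derivatives. Together with the spectral theorem, this gives
\[
 \|(P-E)^n\phi_z\|\le C_nh^{n/2}(1+E)^n,\qquad
 \|(P-E)^{-n}f\|\le C_nr_0^{-n}(1+E)^{-n}.
\]
The supports of the $\psi_a$ have bounded overlap. So, for this $k$, the sum of $|\langle f,\phi_z\rangle|^2$ over $a$ is at most $C_nh^{2n\eps_0}$. For any fixed $L$, the terms with $|k|\le h^{-L}$ therefore contribute $O(h^\infty)$. Parseval's identity for first derivatives gives
\[
 \sum_z|z|^2|\langle f,\phi_z\rangle|^2\le C(\|h\nabla f\|^2+\|f\|^2)\le C,
\]
so the remaining terms contribute $O(h^{2L-1})$.
\end{proof}

From now on we keep only the set $Z$ of indices with $0.9\le|z|\le2.1$. There are $O(h^{-d})$ of them over any ball of radius $2$ in $M$. For $1\le r\le h^{-1/2}$ and $p\in X$, at most $Cr^{2d}$ of them satisfy $\rho(p,z)\le r$. Put
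\[
 c_s(z)=\langle U(s)u_0,\phi_z\rangle,\qquad m_s(z)=|c_s(z)|^2\qquad(z\in Z).
\]
We regard $m_s$ as a measure on $X$. By Lemma~\ref{energy-lemma} its mass is $1-O(h^\infty)$.

\subsection{Propagation}
The matrix $A_s(z',z)=\langle U(s)\phi_z,\phi_{z'}\rangle$ is a contraction on $\ell^2(Z)$, and $A_s^*=A_{-s}$. Lemma~\ref{energy-lemma} gives
\begin{equation}\label{evolve}
 c_{s+s'}=A_{s'}c_s+O_{\ell^2}(h^\infty).
\end{equation}
The next lemma is the usual propagation of coherent states, as in~\cite{CR97}. We need the remainder in operator norm, because $M$ may have exponential volume growth.

\begin{lemma}\label{kernel-lemma}
There is $\tau\in(0,1]$, depending only on $M$, with the following property. For $|s|\le\tau$, let $A^0_s$ be the restriction of $A_s$ to the entries with $\dist(\Phi^sz,z')\le r_0$. Then, for every $L$,
\[
 |A_s^0(z',z)|\le C_L\,\rho(\Phi^sz,z')^{-L},\qquad \|A_s-A_s^0\|_{\ell^2\to\ell^2}=O(h^\infty).
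\]
\end{lemma}
\begin{proof}
Choose $\tau$ so that the trajectory of $z$ stays well inside a normal chart of fixed radius at most $1$ about $x(z)$. Write it in canonical coordinates as $(y(s),\xi(s))$. Multiplication by $(\det g)^{1/4}$ turns $P$ into $\frac12hD_ig^{ij}hD_j+h^2q$, with $q$ smooth. Apply $ih\partial_s-P$ to
\begin{equation}\label{ansatz}
 h^{-d/4}\exp\Bigl(\frac ih\Bigl(\frac{s|z|^2}2+\xi(s)\cdot(y-y(s))\Bigr)\Bigr)\,b\Bigl(s,\frac{y-y(s)}{h^{1/2}}\Bigr)
\end{equation}
and expand the coefficients in Taylor series at $y(s)$. The terms of order $1$ and $h^{1/2}$ cancel by Hamilton's equations. What remains acts on $b$ as
\[
 h\bigl(i\partial_s-L_0(s)-h^{1/2}L_1(s)-hL_2(s)-\cdots\bigr).
\]
Here the $L_j$ are differential operators with polynomial coefficients. The operator $L_0$ is the Weyl quantization of a real quadratic form, so its propagator preserves the Schwartz class.

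Solve successively for finitely many terms of $b=\sum h^{j/2}b_j$, and multiply by a fixed cutoff in the chart. For each $n$ this gives a function $\tilde\phi_z(s)$ of the form \eqref{ansatz}, with $b$ bounded in the Schwartz class, which is supported in $B(x(z),1)$ and satisfies
\[
 \tilde\phi_z(0)=\phi_z,\qquad\|(ih\partial_s-P)\tilde\phi_z\|_{L^2}\le C_nh^n .
\]
The bounds are uniform in $z$ by bounded geometry. The supports overlap $O(h^{-d})$ times. By Duhamel's formula, the matrix $\tilde A_s(z',z)=\langle\tilde\phi_z(s),\phi_{z'}\rangle$ therefore satisfies $\|A_s-\tilde A_s\|\le C_nh^{n-1-d/2}$.

The entry $\tilde A_s(z',z)$ vanishes unless $\supp\phi_{z'}$ meets the support of the cutoff. In that case $\phi_{z'}$, written in the same chart, is also a packet of the form \eqref{ansatz}, centered at $z'$. Indeed, the nonlinear part of the change of coordinates is absorbed into the amplitude. Integration by parts gives $|\tilde A_s(z',z)|\le C_{L,n}\rho(\Phi^sz,z')^{-L}$.

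On the support of $A_s^0$ we have $\rho\le2h^{-\eps_0}$, and off it we have $\rho\ge h^{-\eps_0}$. Both $A_s^0$ and $\tilde A_s$ have $O(h^{-d})$ nonzero entries in each row and column. The two claims follow by Schur's test, since $n$ and $L$ are arbitrary.
\end{proof}

Since $A_{s'}$ is a contraction, \eqref{evolve} and Lemma~\ref{kernel-lemma} imply that for $S\subset Z$ and $|s'|\le\tau$,
\begin{equation}\label{FS}
 m_{s+s'}(S)\le m_s\{z;\ \dist(\Phi^{s'}z,S)\le r_0\}+O(h^\infty).
\end{equation}
We also need a weighted bound. Call $\omega:X\to[0,1]$ \emph{tempered} if $\omega(p)\le\rho(p,q)^K\omega(q)$ for all $p,q$. We transport such a weight by the rule
\[
 \omega_s(p)=\sup_{q\in X}\ \omega(q)\,\rho(\Phi^sq,p)^{-K}.
\]
Each $\omega_s$ is again tempered, and $\omega_0=\omega$. By \eqref{lip},
\begin{equation}\label{transport}
 \omega_{s+s'}(\Phi^{s'}p)\le e^{\Lambda K|s'|}\omega_s(p).
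\end{equation}

\begin{lemma}\label{weight-lemma}
Let $\omega$ be tempered, fix $s_0$, and put $\mathcal E(s)=\int\omega_{s-s_0}\,dm_s$. Then for all $s,s'$,
\[
 \mathcal E(s+s')\le Ce^{C|s'|}\bigl(\mathcal E(s)+O(h^\infty)\bigr).
\]
\end{lemma}
\begin{proof}
We may take $s_0=0$. For $|s'|\le\tau$, temperedness and \eqref{transport} give $\omega_{s+s'}(z')\le C\rho(\Phi^{s'}z,z')^K\omega_s(z)$. By Lemma~\ref{kernel-lemma} and Schur's test, $A^0_{s'}$ is bounded from $\ell^2(\omega_s)$ to $\ell^2(\omega_{s+s'})$. With \eqref{evolve} this proves the claim for $|s'|\le\tau$, and the general case follows by iteration.
\end{proof}

\section{The Discrete Problem}\label{discrete-section}
We now build a random sequence in $Z$ whose marginals are essentially the measures $m_{k\tau}$.

\subsection{One step}

\begin{lemma}\label{flow-lemma}
Let $S,S'$ be finite sets, and let $c\in\ell^2(S)$ and $c'\in\ell^2(S')$ have norm at most $1$. Let $A,A^0:\ell^2(S)\to\ell^2(S')$ satisfy
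\[
 \|A\|\le1,\qquad\|c-A^*c'\|+\|A-A^0\|\le\delta .
\]
Then there is a positive measure $\pi$ on $S\times S'$, of mass at least $\|c\|^2-2\delta$, whose marginals are at most $|c|^2$ and $|c'|^2$, and such that
\begin{equation}\label{capacity}
 \pi(z,z')\le\kappa(z,z'):=2\,|c(z)|\,|A^0(z',z)|\,|c'(z')|.
\end{equation}
\end{lemma}
\begin{proof}
Join a source to each $z\in S$ with capacity $|c(z)|^2$, join $z$ to $z'\in S'$ with capacity $\kappa(z,z')$, and join $z'$ to a sink with capacity $|c'(z')|^2$. Consider the cut that leaves $E\subset S$ and $F\subset S'$ on the side of the source. Writing $c_E=1_Ec$, its capacity is
\[
 \|c\|^2-\|c_E\|^2+\kappa(E\times F^c)+\|c'_F\|^2 .
\]
On the other hand,
\begin{align*}
 \|c_E\|^2=\langle c_E,c\rangle&\le|\langle Ac_E,c'_F\rangle|+|\langle A^0c_E,c'_{F^c}\rangle|+\delta\\
 &\le\tfrac12\|c_E\|^2+\tfrac12\|c'_F\|^2+\tfrac12\kappa(E\times F^c)+\delta .
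\end{align*}
So every cut has capacity at least $\|c\|^2-2\delta$. By the Max-Flow Min-Cut theorem~\cite{FF56} there is a flow of at least this value. Let $\pi$ be its restriction to the middle edges.
\end{proof}

\subsection{Many steps}
Fix $\beta=\tau/4$. To a sequence $(z_k)_{k_-\le k\le k_+}$ in $X$ we associate the jumps
\[
 J_k=\rho(\Phi^\tau z_k,z_{k+1}),\qquad k_-\le k<k_+ .
\]
For $k_-\tau\le s<k_+\tau$ and $n=\lfloor s/\tau\rfloor$, we put
\[
 z(s)=\Phi^{s-n\tau}z_n,\qquad D(s)=\max_ke^{-\beta|k-n|}J_k\ \ge1 .
\]
The quantity $h^{1/2}D(s)$ will bound the distance from $z(s)$ to the shadowing geodesic.

\begin{propn}\label{path-propn}
Suppose $k_+-k_-$ is at most a fixed power of $h^{-1}$. There is a random sequence $(z_k)_{k_-\le k\le k_+}$ in $Z$, taking finitely many values, such that $\dist(\Phi^\tau z_k,z_{k+1})\le r_0$ and the law of $z_k$ is $m_{k\tau}+O_{\ell^1}(h^\infty)$. Moreover, for every tempered $\omega:X\to[0,1]$, every $s\in[k_-\tau,k_+\tau)$ and every $L\ge0$,
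\begin{align}
 \int\omega\,dm_s&\le C\,\Exp\,\omega(z(s))+O(h^\infty),\label{marginal}\\
 \Exp\bigl[D(s)^L\omega(z(s))\bigr]&\le C_L\Bigl(\int\omega\,dm_s+O(h^\infty)\Bigr).\label{moment}
\end{align}
\end{propn}
\begin{proof}
Choose a finite set $S\subset Z$ that carries all but $e^{-1/h}$ of each measure $m_{k\tau}$. Apply Lemma~\ref{flow-lemma} to the restrictions to $S$ of $c_{k\tau}$, $c_{(k+1)\tau}$, $A_\tau$ and $A^0_\tau$. By \eqref{evolve} and Lemma~\ref{kernel-lemma} we may take $\delta=O(h^\infty)$. Call the resulting measure $\pi_k$.

Start a Markov chain at $z\in S$ with probability $m_{k_-\tau}(z)$. At step $k$, move from $z$ to $z'$ with probability $\pi_k(z,z')/m_{k\tau}(z)$. Whenever these probabilities add up to less than one, kill the chain with the remaining probability. By induction, the chain is at $z$ at step $k$ with probability at most $m_{k\tau}(z)$. So it is killed at any given step with probability $O(h^\infty)$, and it survives all steps with probability $1-O(h^\infty)$. We condition on survival. This gives the claims on the jumps and on the law of $z_k$. By \eqref{capacity}, it also gives
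\begin{equation}\label{pair}
 \Prob(z_k=z,\ z_{k+1}=z')\le2\,|A^0_\tau(z',z)|\,\bigl(m_{k\tau}(z)+m_{(k+1)\tau}(z')\bigr).
\end{equation}

Now fix $\omega$ and $s$, and put
\[
 \omega^k=\omega_{k\tau-s},\qquad\mathcal E_k=\int\omega^k\,dm_{k\tau},\qquad\mathcal E=\int\omega\,dm_s .
\]
By Lemma~\ref{weight-lemma},
\begin{equation}\label{Ek}
 \mathcal E\le C\mathcal E_n+O(h^\infty),\qquad\mathcal E_k\le Ce^{C|k-n|}\bigl(\mathcal E+O(h^\infty)\bigr).
\end{equation}
By \eqref{transport} we have $\omega^n(z_n)\le C\omega(z(s))$, so the first inequality gives \eqref{marginal}.

It is enough to prove \eqref{moment} for large $L$. Below, $C$ does not depend on $L$. Given a sequence, let $k$ attain the maximum in $D(s)$. Then $J_j\le J_k$ whenever $|j-n|\le|k-n|$. Adding up the jumps between $n$ and $k$ by means of \eqref{lip}, we get
\[
 \rho\bigl(\Phi^{k\tau-s}z(s),z_k\bigr)=\rho\bigl(\Phi^{(k-n)\tau}z_n,z_k\bigr)\le Ce^{C|k-n|}J_k .
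\]
The definition of $\omega^k$ now gives $\omega(z(s))\le Ce^{C|k-n|}J_k^K\omega^k(z_k)$. Thus every sequence satisfies
\begin{equation}\label{worst}
 D(s)^L\omega(z(s))\le C\sum_ke^{(C-\beta L)|k-n|}J_k^{L+K}\omega^k(z_k).
\end{equation}
We estimate the expectation of each term by \eqref{pair}. In the part containing $m_{(k+1)\tau}(z')$ we use $\omega^k(z)\le C\rho(\Phi^\tau z,z')^K\omega^{k+1}(z')$. The decay of $A^0_\tau$ absorbs all powers of $\rho(\Phi^\tau z,z')$, and so
\[
 \Exp\bigl[J_k^{L+K}\omega^k(z_k)\bigr]\le C_L(\mathcal E_k+\mathcal E_{k+1}).
\]
Insert this and \eqref{Ek} into \eqref{worst}. The exponential rates $C$ are independent of $L$, so for large $L$ the sum over $k$ converges. This proves \eqref{moment}.
\end{proof}

\section{The Geodesic Tube Decomposition}\label{decomp-section}

\subsection{Shadowing}
The following is a form of the classical shadowing lemma. We include a proof because $M$ need not be compact and the jumps have varying sizes.

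\begin{lemma}\label{shadow-lemma}
There are $\delta_0,C>0$, depending only on $M$, such that the following holds. Let $(z_k)_{k_-\le k\le k_+}$ satisfy $0.9\le|z_k|\le2.1$ and $\delta_k:=\dist(\Phi^\tau z_k,z_{k+1})\le\delta_0$. Put $\delta_n^*=\max_ke^{-\beta|k-n|}\delta_k$. Then there are a unit speed geodesic $\zeta$ and a piecewise linear function $\sigma$, with $1/2\le\sigma'\le5/2$, such that for $n\tau\le s<(n+1)\tau$,
\[
 \bigl|\sigma'(s)-|z_n|\bigr|+\dist\bigl(|z_n|\,\dot\zeta(\sigma(s)),\,z(s)\bigr)\le C\delta_n^* .
\]
Here $\sigma'$ denotes the right derivative.
\end{lemma}
\begin{proof}
Lift the sequence to the universal cover. Let $b(\ell)$ be the broken geodesic through the points $x(z_k)=b(\ell_k)$, parametrized by length. The length and the unit tangents of a geodesic segment of length comparable to $\tau$ are Lipschitz functions of its endpoints. Hence $\ell_{k+1}-\ell_k=\tau|z_k|+O(\delta_k)\ge\tau/2$. Also, the initial and final tangents of the $k$th segment are within $C\delta_k$ of $z_k/|z_k|$ and $z_{k+1}/|z_{k+1}|$. So $b$ turns at an interior vertex by an angle $\theta_k\le C(\delta_{k-1}+\delta_k)$.

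Let $\zeta$ be a complete geodesic through the two endpoints of $b$, and let $r=\dist(\cdot,\zeta)$. The function $r$ is convex. Off $\zeta$, the Hessian comparison theorem gives $\nabla^2r\ge\tanh r\,(g-dr\otimes dr)$, and hence $\nabla^2\sinh r\ge(\sinh r)g$.

Put $F(\ell)=\sinh r(b(\ell))$. On each segment, $F''\ge F$ in the sense of distributions. Since $\cosh r\le1+\sinh r$, the jump of $F'$ at $\ell_k$ is at least $-\theta_k(1+F(\ell_k))$. As $F$ vanishes at both ends, the maximum principle gives
\[
 F(\ell)\le\frac12\sum_ke^{-|\ell-\ell_k|}\,\theta_k\,(1+F(\ell_k)).
\]
First, this yields $\max F\le C\delta_0(1+\max F)$, so that $F\le1$ if $\delta_0$ is small. Using it again, we get $F\le C\sum_ke^{-\tau|k-n|/2}\delta_k\le C\delta_n^*$ on the $n$th segment.

Let $\zeta(\sigma_k)$ be the point of $\zeta$ nearest to $x(z_k)$. The endpoints of the $n$th segment are within $C\delta_n^*$ of $\zeta(\sigma_n)$ and $\zeta(\sigma_{n+1})$. Therefore $|\sigma_{n+1}-\sigma_n|=\tau|z_n|+O(\delta_n^*)$, and the tangents of that segment are within $C\delta^*_n$ of $\pm\dot\zeta$, the sign being that of $\sigma_{n+1}-\sigma_n$. The angles $\theta_k$ are small, so all these signs agree, and we orient $\zeta$ to make them positive. Let $\sigma$ interpolate linearly between the values $\sigma(k\tau)=\sigma_k$, and project to $M$.
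\end{proof}

When $M$ is closed we use two known facts about the flow on the unit tangent bundle. Both hold for all small $\delta>0$.
\begin{enumerate}
\item[(M)] For all $p,q$ and $s\ge C\log(1/\delta)$, the set $\Phi^sB(p,\delta)$ meets $B(q,\delta)$.
\item[(P)] If $\dist(p,q)\le\delta$, there is $p'$ with $\dist(\Phi^sp',\Phi^sp)\le C\delta e^{s/C}$ for $s\le0$ and $\dist(\Phi^sp',\Phi^sq)\le C\delta$ for $s\ge0$.
\end{enumerate}
Liverani's theorem~\cite{L04} bounds the correlation of $f_1$ and $f_2\circ\Phi^s$, for the Liouville measure, by $Ce^{-s/C}\|f_1\|_{C^1}\|f_2\|_{C^1}$. Applied to bump functions, it gives (M). Fact (P) is the local product structure of an Anosov flow~\cite{KH95}: the point $p'$ lies on the strong unstable manifold of $p$ and the weak stable manifold of $q$.

\subsection{Geodesic paths}

\begin{proof}[Proof of Theorem~\ref{tube-thm}]
Take $\eps_0=1/4$. Apply Proposition~\ref{path-propn} on a range of steps covering $|s|\le2\lambda R$. Apply Lemma~\ref{shadow-lemma} to each of the finitely many sequences, and put $\gamma(t)=\zeta(\sigma(2\lambda t))$. These are geodesic paths. We let the $w_i$ be their probabilities.

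Let $\omega$ be tempered on $M$ with $\sup\omega=1$. Its pullback to $X$ is tempered. By \eqref{parseval} and Lemma~\ref{energy-lemma}, the quantities $\int\omega|u_t|^2$ and $\mathcal E=\int\omega\,dm_s$ are comparable up to $O(h^\infty)$. Since $\delta_n^*\le h^{1/2}D(s)$, we have
\begin{equation}\label{close}
 \dist\bigl(\gamma(t),x(z(s))\bigr)\le Ch^{1/2}D(s).
\end{equation}
Thus each of $\omega(\gamma(t))$ and $\omega(z(s))$ is at most $CD(s)^K$ times the other. By \eqref{moment},
\[
 \Exp\,\omega(\gamma(t))\le C\mathcal E+O(h^\infty).
\]
By \eqref{marginal}, the Cauchy--Schwarz inequality and \eqref{moment},
\begin{align*}
 \mathcal E&\le C\bigl(\Exp[D(s)^K\omega(z(s))]\bigr)^{1/2}\bigl(\Exp\,\omega(\gamma(t))\bigr)^{1/2}+O(h^\infty)\\
 &\le\tfrac12\mathcal E+C\,\Exp\,\omega(\gamma(t))+O(h^\infty).
\end{align*}
This proves \eqref{upper} and \eqref{lower}.

Now let $M$ be closed and $R$ arbitrary. There is an integer $n_0$ such that any two vectors with lengths in $[0.9,2.1]$ are joined by a sequence as in Lemma~\ref{shadow-lemma} with exactly $n_0$ steps. Indeed, a fixed number of steps at each end changes the length to $1$, and (M) provides the middle part.

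Let $B=\lceil h^{-K}\rceil$, and choose an offset $o\in\{0,\dots,B-1\}$ uniformly at random. On each block $o+jB\le k\le o+(j+1)B-n_0$, take an independent sequence from Proposition~\ref{path-propn}. Use finitely many blocks, enough to cover $|s|\le2\lambda R$. Join consecutive blocks by $n_0$ steps, and apply Lemma~\ref{shadow-lemma} to the whole sequence.

Fix $t$, and let $n=\lfloor s/\tau\rfloor$. Outside a set of offsets of probability $O(h^K\log(1/h))$, the index $n$ lies in a block, at distance at least $\beta^{-1}\log(1/h)$ from its ends. The jumps outside that block then contribute at most $h$ to $\delta_n^*$. So \eqref{close} holds with $D(s)$ computed within the block, and the argument above applies conditionally on such an offset. We obtain \eqref{upper} and \eqref{lower} with additive error $O(h^K\log(1/h))$. Since $M$ has finite diameter, $\inf\omega\ge C^{-1}h^{K/2}$, and this error can be absorbed.
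\end{proof}

\subsection{Constant speed}
For Theorem~\ref{ensemble-thm} we must prevent the change of parameter $\sigma$ from accumulating. We do so with a quantitative form of Bowen's specification property.

\begin{lemma}\label{glue-lemma}
Let $M$ be closed. There is $G=O(\log(1/h))$ with the following property. Let $p_1,\dots,p_n$ be vectors of the same length $a\in[1,2]$, and let $s_1,\dots,s_{n+1}$ satisfy $s_{j+1}-s_j\ge G+1$. Then there is a vector $p$ of length $a$ such that, for every $j$,
\[
 \dist(\Phi^sp,\Phi^{s-s_j}p_j)\le h\qquad\text{for }s_j\le s\le s_{j+1}-G .
\]
\end{lemma}
\begin{proof}
After rescaling time we may take $a=1$. Let $\delta=h^2$ and take $G$ from (M). Start with the orbit $\Phi^{s-s_1}p_1$. Suppose that an orbit has been chosen at stage $j$, and that it is at $q$ at time $s_{j+1}-G$. By (M) there is $q'\in B(q,\delta)$ with $\Phi^Gq'\in B(p_{j+1},\delta)$. Use (P) at time $s_{j+1}-G$ to switch to the future of $q'$, and use it again at time $s_{j+1}$ to switch to the future of $p_{j+1}$.

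The new orbit is within $C\delta$ of $\Phi^{s-s_{j+1}}p_{j+1}$ for all $s\ge s_{j+1}$. For $s\le s_{j+1}-G$ it differs from the old orbit by at most $C\delta e^{-(s_{j+1}-G-s)/C}$. The constants do not depend on $j$, so these corrections sum to $O(h^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ensemble-thm}]
Take $\eps_0=(\eps-\eta)/3$ and $B=\lceil h^{-\eta-\eps_0}\rceil$. Then
\[
 Br_0=o(h^{1/2-\eps}),\qquad G/B=o(h^\eta).
\]
We first work on a bounded range of $s$, with constants independent of the range.

\emph{Narrow spectrum.} Suppose that the spectral support of $u_0$ for $h\sqrt{-\Delta}$ lies within $2h^{1/2}$ of some $a\in[1,2]$. Choose a uniformly random offset $o\in\{0,\dots,B-1\}$ and put $s_j=(o+jB)\tau$. On each block $[s_j,s_{j+1}]$ take an independent sequence from Proposition~\ref{path-propn}. Apply Lemma~\ref{shadow-lemma} to that block alone, and set $p_j=a\dot\zeta(\sigma(s_j))$.

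For a given block, Lemma~\ref{energy-lemma} shows that with probability $1-O(h^\infty)$ all its points satisfy $||z_k|-a|\le2r_0$. Since $\delta_n^*\le r_0$, we then have $\sigma'=a+O(r_0)$, and so
\[
 \dist(\Phi^{s-s_j}p_j,z(s))\le CBr_0\qquad\text{for }s_j\le s<s_{j+1}.
\]
Let $p$ be the random vector obtained from the $p_j$ by Lemma~\ref{glue-lemma}.

Fix $s$ and $S\subset Z$. Conditionally on any offset, \eqref{FS} gives
\[
 m_s(S)\le\Prob\bigl(\dist(z(s),S)\le r_0\bigr)+O(h^\infty).
\]
The time $s$ falls in the last $G$ units of its block with probability $O(G/B)$. Averaging over the other offsets, we obtain
\begin{equation}\label{narrow}
 m_s(S)\le(1+CG/B)\,\Prob\bigl(\dist(\Phi^sp,S)\le CBr_0\bigr)+O(h^\infty).
\end{equation}

\emph{General spectrum.} Choose a real $\chi\in C_c^\infty(-1,1)$ with $\sum_j\chi(\cdot-j)^2=1$, and put $\chi_j=\chi(h^{-1/2}P-j)$. Only $O(h^{-1/2})$ of the functions $\chi_ju_0$ are nonzero, each has narrow spectrum, and $\sum_j\|\chi_ju_0\|^2=1$. Let $m_s^j$ be the measure associated with $\chi_ju_0$. We have
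\[
 \chi_j=\frac1{2\pi}\int\hat\chi(\theta)\,e^{-ij\theta}\,U(-h^{1/2}\theta)\,d\theta ,
\]
and the range $|\theta|>h^{-\eps_0}$ contributes $O(h^\infty)$. By Lemma~\ref{kernel-lemma}, the matrix of $\chi_j$ on $\ell^2(Z)$ is therefore supported on $\dist(z,z')\le4r_0$, up to an operator of norm $O(h^\infty)$. Now $U(s)u_0=\sum_j\chi_jU(s)\chi_ju_0$, and $(f_j)\mapsto\sum_j\chi_jf_j$ is a contraction from $\ell^2(L^2)$ to $L^2$. Hence
\[
 m_s(S)\le\sum_jm_s^j\{z;\ \dist(z,S)\le4r_0\}+O(h^\infty).
\]

Let $\nu_j$ be the law of $p$ for the normalized solution with data $\chi_ju_0/\|\chi_ju_0\|$. Let $\mathcal L$ be the normalized Liouville measure on $X$, and put
\[
 \nu=(1+CG/B)\sum_j\|\chi_ju_0\|^2\nu_j+h\mathcal L .
\]
The mass of $\nu$ lies between $1$ and $1+h^\eta$. The measure $h\mathcal L$ is invariant, and it gives mass at least $C^{-1}h^{d+1}$ to every ball of radius $h^{1/2}$. So it absorbs the errors in \eqref{narrow}. For every nonempty $S\subset Z$ we get
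\begin{equation}\label{phase}
 m_s(S)+h^{d+2}\le\nu\bigl\{p;\ \dist(\Phi^sp,S)\le\tfrac12h^{1/2-\eps}\bigr\}.
\end{equation}
Let the range of $s$ increase to $\Real$, and pass to a weak limit of the measures $\nu$ on the compact set $X$. The sets on the right are closed, so the limit satisfies \eqref{phase} for all $s\in\Real$.

Finally, given a nonempty $E\subset M$, let $S$ consist of all $z\in Z$ with $\dist(x(z),E)\le2h^{1/2}$. By \eqref{parseval} and Lemma~\ref{energy-lemma}, $\int_E|u_t|^2\le m_s(S)+O(h^\infty)$. Now apply \eqref{phase}.
\end{proof}

\emph{Remark:} Take $\eps=1/4$ and any $\eta<1/4$, and let $\bar\nu$ be $\nu$ normalized to mass $1$. Let $f:X\to[0,1]$ be $1$-Lipschitz. Applying \eqref{phase} to the superlevel sets of $f$ and of $1-f$, and integrating over the level, gives
\begin{equation}\label{wasserstein}
 \sup_{s\in\Real}\ \Bigl|\int f\,dm_s-\int f\circ\Phi^s\,d\bar\nu\Bigr|\le Ch^{\eta}.
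\end{equation}

\section{Applications to weighted and bilinear estimates}\label{app-section}

\subsection{Weighted estimates}

\begin{proof}[Proof of Theorem~\ref{MT-thm}]
Apply Theorem~\ref{tube-thm} with $2N+1$ in place of $N$. The weights $V^*\ge V$ and $(\mathcal NV)^*\ge\mathcal NV$ are tempered. The speed of $\gamma_i$ lies between $\lambda$ and $5\lambda$, so
\[
 \lambda\int_{-R}^RV^*(\gamma_i(t))\,dt\le\mathcal NV(\gamma_i(0)).
\]
Integrating \eqref{upper} in time therefore gives
\[
 \lambda\int_{-R}^R\int_MV|u_t|^2\,dt\le C\sum_iw_i\,(\mathcal NV)^*(\gamma_i(0))+2\lambda^{-N}\sup V.
\]
Now use \eqref{lower} at $t=0$, noting that $\mathcal NV\le10\lambda R\sup V$. This proves \eqref{stein}. Integrating $V^*$ along a geodesic through a point $x$ shows that $V(x)\le C\lambda^{1/2}\mathcal NV(x)$, so \eqref{MT} follows. For closed $M$ there are no error terms and no restriction on $R$.
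\end{proof}

\subsection{Bilinear Strichartz}
As in~\cite{H15}, the estimate expresses the fact that a fast particle meets a slow one only briefly. Theorem~\ref{tube-thm} replaces the fast wave by particles. The slow wave is handled by the following flux bound.

\begin{lemma}\label{flux-lemma}
Let $M$ be simply connected, and let $\gamma$ be a geodesic path. Let $v$ be a solution with spectral support in $[0,\mu]$, and let $0<\kappa\le\mu\le c_0\lambda$ with $c_0$ small. Then for all $R$,
\[
 \int_{-R}^R\int_M\bigl(1+\kappa\dist(y,\gamma(t))\bigr)^{-2}|v_t(y)|^2\,dy\,dt\le\frac C{\kappa\lambda}\|v_0\|_{L^2}^2 .
\]
\end{lemma}
\begin{proof}
We first show that if $\theta>0$ is bounded and $\theta(x)\le(1+\mu\dist(x,y))^2\theta(y)$, then
\begin{equation}\label{bernstein}
 \int\theta|\nabla v_t|^2\le C\mu^2\int\theta|v_t|^2 .
\end{equation}
By the spectral theorem there is a fixed Schwartz function $k$ with
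\[
 \Delta v_t=\mu^2\int k(r)\cos(r\sqrt{-\Delta}/\mu)\,v_t\,dr.
\]
Put $H=2(1+|r|)^2$. By finite propagation speed, the cosine maps functions supported in one of the sets $\{H^j\le\theta<H^{j+1}\}$ to functions supported in that set and its two neighbors. So its norm on $L^2(\theta)$ is at most $3H$. Hence $\|\Delta v_t\|_{L^2(\theta)}\le C\mu^2\|v_t\|_{L^2(\theta)}$. Since $|\nabla\theta|\le2\mu\theta$, an integration by parts gives \eqref{bernstein}.

Let $o=\gamma(-R)$ and $f(y,t)=\kappa(\dist(\gamma(t),o)-\dist(y,o))$. Geodesics in $M$ are minimizing, so $\partial_tf\ge\kappa\lambda$. Also $|\nabla f|\le\kappa$, so \eqref{bernstein} applies to $\theta=(1+f^2)^{-1}$. Local conservation of mass gives
\[
 \frac d{dt}\int\arctan(f)\,|v_t|^2\ge\kappa\lambda\int\theta|v_t|^2-2\kappa\int\theta|v_t||\nabla v_t|\ge\frac{\kappa\lambda}2\int\theta|v_t|^2 .
\]
Integrate in $t$, and use $|f(y,t)|\le\kappa\dist(y,\gamma(t))$.
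\end{proof}

\begin{proof}[Proof of Theorem~\ref{bilinear-thm}]
Normalize $\|u_0\|_{L^2}=\|v_0\|_{L^2}=1$. For bounded $\lambda$ the claim follows from Sobolev embedding, so let $\lambda$ be large. Put $\kappa=\min(\mu,\lambda^{1/2})$. Divide $[-\lambda^N,\lambda^N]$ into equal intervals $I$ with $|I|\approx\lambda^{-3/2}$. The weights
\[
 \omega_I^v(x)=\frac1{|I|}\int_I\int_M(1+\kappa\dist(x,y))^{-2}|v_t(y)|^2\,dy\,dt
\]
are tempered with $K=2$, and are at most $1$. During $I$ a geodesic path moves a distance $O(\kappa^{-1})$. So \eqref{upper}, with $N+2$ in place of $N$, and Lemma~\ref{flux-lemma} give
\begin{equation}\label{global}
 \sum_I\int_I\int_M\omega_I^v\,|u_t|^2\,dt\le\frac C{\kappa\lambda}.
\end{equation}
The same holds with $u$ and $v$ replaced by any of the solutions
\[
 u^{(j)}=(\lambda^{-2}\Delta)^ju\quad(-1\le j\le d+2),\qquad v^{(j)}=(\mu^{-2}\Delta)^jv\quad(0\le j\le d+2).
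\]

Suppose first that $\mu\le\lambda^{1/2}$. We use interior elliptic estimates at scale $\mu^{-1}$, together with $\partial_tv=i\mu^2v^{(1)}$ and $\mu^2|I|\le C$. They give $|v_t(x)|^2\le C\mu^d\sum_j\omega_I^{v^{(j)}}(x)$ for $t\in I$. The theorem follows from \eqref{global}.

Now let $\mu>\lambda^{1/2}$, so that $\kappa\lambda|I|\approx1$. Let $B_a=B(x_a,3\lambda^{-1/2})$, and define the local masses
\[
 \mathcal M_u(a,I)=\sum_j\frac1{|I|}\int_I\int_{B_a}|u_t^{(j)}|^2\,dt,
\]
and likewise $\mathcal M_v(a,I)$. On $B_a$ we have $\mathcal M_v(a,I)\le C\sum_j\omega_I^{v^{(j)}}$, so \eqref{global} gives $\sum_{a,I}\mathcal M_u\mathcal M_v\le C$. Since $\sum_a\psi_a^4\ge C^{-1}$, it remains to prove
\begin{equation}\label{local}
 \|(\psi_au)(\psi_av)\|^2_{L^2(M\times I)}\le C\mu^{d-1}\lambda^{-1}\mathcal M_u(a,I)\,\mathcal M_v(a,I).
\end{equation}

At this scale the problem is Euclidean. Work in normal coordinates at $x_a$, let $\Delta_0$ be the flat Laplacian, and put
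\[
 \|F\|_Y=|I|^{-1/2}\|F\|_{L^2(\Real^d\times I)}+|I|^{1/2}\|(i\partial_t+\Delta_0)F\|_{L^2(\Real^d\times I)} .
\]
Let $\Pi_n$, for $n=2^j\lambda^{1/2}$ and $j\ge0$, be Euclidean Littlewood--Paley projections, the first of which includes all lower frequencies. Then
\begin{equation}\label{euclid}
 \|\Pi_{n_1}F_1\cdot\Pi_{n_2}F_2\|_{L^2(\Real^d\times I)}\le Cn_1^{-1/2}n_2^{(d-1)/2}\|\Pi_{n_1}F_1\|_Y\|\Pi_{n_2}F_2\|_Y .
\end{equation}
For free solutions this is Bourgain's estimate~\cite{B98,H15} when $n_1$ and $n_2$ are far apart, and it follows from the $L^4$ Strichartz estimate when they are comparable. Duhamel's formula extends it to $Y$.

Let $\psi$ be any cutoff with the same support and derivative bounds as $\psi_a$. For a solution $w$,
\[
 (i\partial_t+\Delta_0)(\psi w)=[\Delta_0,\psi]w+\psi(\Delta_0-\Delta)w .
\]
On $B_a$ we have $\partial^\alpha(g^{ij}-\delta^{ij})=O(\lambda^{-1+|\alpha|/2})$. By interior elliptic estimates, each derivative of $u$ or $u^{(-1)}$ costs a factor $\lambda$ relative to $\mathcal M_u^{1/2}$, and each derivative of $v$ costs a factor $\mu$ relative to $\mathcal M_v^{1/2}$. The right side thus costs at most $C\lambda^{3/2}\approx|I|^{-1}$. We conclude that
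\[
 \|\psi u\|_Y+\|\psi u^{(-1)}\|_Y\le C\mathcal M_u^{1/2},\qquad
 \|\partial^\alpha(\psi v)\|_Y\le C\mu^{|\alpha|}\mathcal M_v^{1/2}\quad(|\alpha|\le d).
\]
Moreover, for suitable cutoffs $\psi^\alpha$ of the same type,
\[
 \psi_au=\lambda^{-2}\psi_a\Delta u^{(-1)}=\sum_{|\alpha|\le2}\lambda^{-1-|\alpha|/2}\,\partial^\alpha(\psi^\alpha u^{(-1)}).
\]
Therefore
\begin{align*}
 \|\Pi_n(\psi_au)\|_Y&\le C\min\bigl(1,(n/\lambda)^2\bigr)\mathcal M_u^{1/2},\\
 \|\Pi_n(\psi_av)\|_Y&\le C\min\bigl(1,(\mu/n)^d\bigr)\mathcal M_v^{1/2}.
\end{align*}
Summing \eqref{euclid} over $n_1$ and $n_2$ proves \eqref{local}.
\end{proof}

\subsection{Sharpness}
Cairo's theorem~\cite{C25}, applied to the paraboloid, says that there is no constant $C$ for which
\begin{equation}\label{flatMT}
 \int_{\Real\times\Real^{d-1}}W_0(s,y)\,|e^{is\Delta}F(y)|^2\,ds\,dy\le C\,\|F\|_{L^2}^2\ \sup_{\text{lines }l}\int_lW_0
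\end{equation}
holds for all weights $W_0\ge0$ and all $F$ with Fourier support in the unit ball.

\begin{propn}\label{sharp-propn}
Let $K>d$. The bound \eqref{upper} of Theorem~\ref{tube-thm} is false on $\Real^d$. It is also false on every $M$ if $\lambda^{1/2}$ is replaced in \eqref{tempered} by $1/r$, where $r=r(\lambda)=o(\lambda^{-1/2})$.
\end{propn}
\begin{proof}
We show that either statement would imply \eqref{flatMT}. In the flat case put $r=\lambda^{-1/2}$. In the curved case we may assume $r\ge\lambda^{-2/3}$, since increasing $r$ shrinks the class of tempered weights. Put $\ell=\lambda r^2$. Then $\ell/r\to\infty$, and $\ell\to0$ in the curved case.

We may take $F$ Schwartz with $\|F\|_{L^2}=1$, and $W_0$ bounded with compact support. Let $W=W_0*(1+|\cdot|)^{-K}$. The spacetime Fourier support of $e^{is\Delta}F$ is bounded, so the left side of \eqref{flatMT} is at most $C\int W|e^{is\Delta}F|^2$. The line integrals of $W$ are at most $C\sup_l\int_lW_0$. Also $W(\xi)\le(1+|\xi-\xi'|)^KW(\xi')$ for all $\xi,\xi'$.

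Take Fermi coordinates $(x_1,x')$ along a geodesic. The metric is Euclidean up to $O(|x'|^2)$, and the Christoffel symbols are $O(|x'|)$. Fix a normalized Schwartz function $F_1$ on $\Real$ and a large number $S$. Consider the Euclidean solution with data
\[
 r^{-d/2}e^{3i\lambda x_1/2}F_1(x_1/r)F(x'/r),
\]
cut off to the chart. In the curved case it solves the equation on $M$ for $|t|\le Sr^2$ with an error $O(\lambda^2r^2)$ in $L^2$, and the time integral of this error is $O(\ell^2)=o(1)$. Applying $\Delta+\frac94\lambda^2$ to the data gives $o(\lambda^2)$. So in both cases, for $|t|\le Sr^2$, this function is within $o(1)$ in $L^2$ of a normalized solution $u$ of frequency $\lambda$.

Put $(s,y)=(x_1/3\ell,\,x'/r)$, and let $V(x)=W(s,y)1_{\{|(s,y)|\le S\}}$. Let $V^*$ be its tempered envelope at scale $r$. In the chart, $V^*\le CW(s,y)$. Integrating \eqref{upper} over $|t|\le Sr^2$ gives
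\[
 r^{-2}\int_{|t|\le Sr^2}\int_MV|u_t|^2\,dt\le C\sup_\zeta\ \ell^{-1}\int_\zeta V^*+o(1),
\]
where $\zeta$ ranges over geodesic segments of length $10S\ell$. As $\lambda\to\infty$, the left side tends to the integral of $W|e^{is\Delta}F|^2$ over the ball of radius $S$.

Parametrize the segments by length divided by $\ell$. Then $\ddot y=O(\ell^2|y|)$ in the curved case, and $\ddot y=0$ in the flat case. Consider any sequence of segments. After passing to a subsequence, either $(s,y)$ tends to infinity almost everywhere along them, or they converge to a segment of a line traversed with $|\dot s|=1/3$. In the first case their contribution tends to zero. So the upper limit of the right side is at most $C\sup_l\int_lW$, with $C$ independent of $S$. Letting $S\to\infty$ gives \eqref{flatMT}, a contradiction.
\end{proof}

\end{document}
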